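# The Steinitz constant of $\ell_p^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $2\le p\le\infty$, every zero-sum family in the unit ball of $\ell_p^d$ can be ordered so that all partial sums have norm $O(\sqrt{d\min(p,\log d)})$. This determines the order of the Steinitz constant for every fixed finite $p$. For $\ell_\infty^d$ it improves the classical bound $d$ to $O(\sqrt{d\log d})$. We also raise the lower bound for the fixed-order Komlós problem from $\Omega(\sqrt{\log d})$ to $\frac12\log d$.

## 1. Introduction

Bansal, Dadush and Garg [BDG] matched Banaszczyk's $O(\sqrt{\log n})$ bound for the Komlós problem algorithmically. Behind that work lies the question whether balancing bounds need to depend on the number $n$ of vectors. For the total sum, Guo, Fang and Lu [GFL] answered it by proving the Komlós conjecture. We treat partial sums.

The *Steinitz constant* $S_p(d)$ is the least $S$ such that every finite zero-sum family in the unit ball of $\ell_p^d$ has an ordering with all partial sums of norm at most $S$.

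**Previous results.**

- Grinberg and Sevastyanov [GS] proved the bound $d$ for every norm. In a fixed order, Bárány and Grinberg [BG] found signs keeping all partial sums within $2d$.
- It is a long-standing conjecture that $S_2(d)$ and $S_\infty(d)$ are $O(\sqrt d)$; see [Bár].
- Banaszczyk [Ban] proved $O(\sqrt d+\sqrt{\log n})$ for $\ell_2$ and $O(\sqrt{d\log n})$ for $\ell_\infty$. See [DJJ] for algorithmic versions.

To my knowledge, no $o(d)$ bound on $S_\infty(d)$ was known. For $p>2$, comparing norms with the conjectured Euclidean bound gives only $O(d^{1-1/p})$.

Throughout, $|\cdot|$ is the Euclidean norm, $\gamma$ is standard Gaussian measure, and $C$ denotes absolute constants.

**Theorem 1.** For $d\ge2$ and $2\le p\le\infty$,
$$S_p(d)\le C\sqrt{d\min(p,\log d)}.$$
Consequently $S_p(d)=\Theta_p(d^{\max(1/2,1/p)})$ for every $1\le p<\infty$.

For $p\le2$ the upper bound follows from the case $p=2$, and the vectors $(e_i-\mathbf 1/d)/2$ give the lower bound. For $p\ge 2$ the lower bound comes from the normalized rows of a Hadamard matrix with its all-ones column deleted.

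The main tool concerns a fixed order.

**Theorem 2.** Let $v_1,\dots,v_n\in\mathbb R^d$ satisfy $|v_i|\le1$. Let $K\subseteq\mathbb R^d$ and $L\subseteq\mathbb R^n$ be closed symmetric convex sets with $\gamma(K)\ge1-1/(100n)$ and $\gamma(L)\ge0.99$. There is $\varepsilon\in\{\pm1\}^n\cap CL$ such that every sum $\sum_{i\le t}\varepsilon_iv_i$ lies in $CK$ and has length at most $C\sqrt d$.

I recall a 2026 announcement by OpenAI of the plain Euclidean bound (without $K$ and $L$), combining a contracting recursion with the method of [GFL]. I could not verify that reference. I credit it with that idea and claim no priority for the Euclidean case. The proof below does not depend on it.

One might hope to get the $\ell_\infty$ case by replacing $\log n$ with $\log d$ in Banaszczyk's $\ell_2\to\ell_\infty$ bound for signed partial sums. That is impossible.

**Theorem 3.** For every $d\ge2$ there is a finite sequence in the Euclidean unit ball of $\mathbb R^d$ such that every signing has a partial sum of $\ell_\infty$-norm at least $\frac12\log d$.

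The previous lower bound was Kintali's $\Omega(\sqrt{\log d})$; see [Hol].

A factor $\sqrt{\log d}$ remains in the conjecture for $S_\infty(d)$, and I do not claim polynomial-time algorithms.

## 2. Proof of Theorem 2

### 2.1 A convex relaxation of signing

An *$A$-strategy* is a rule
$$x_i=\sigma_i+t_i(\sigma_1,\dots,\sigma_{i-1}),\qquad |t_i|\le A,$$
defined for all $\sigma\in[-1,1]^n$. It *guarantees* a property if $x$ has that property for every $\sigma$. The $A$-strategies form a convex set. A 2-strategy yields signs, because we can successively choose $\sigma_i$ so that $x_i=\pm1$.

The next lemma is the splitting argument of Karingula and Lovett [KL], read as a strategy.

**Lemma 4.** Let $P$ be a probability density with mean $z_0$ that vanishes outside a convex set $K$. Suppose that translating $P$ by any $5u_i$ changes it by at most $1/5$ in total variation. Then a $\frac32$-strategy guarantees $z_0+\sum x_iu_i\in K$.

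*Proof.* We induct on $n$, allowing densities on $\mathbb R^m\times\{0,1\}^r$ with $u_i\in\mathbb R^m$. For $n=0$, the mean lies in $K$. Otherwise put $c=5/2$ and $u=u_n$. Let $P'(z,0)$ and $P'(z,1)$ be half the maximum and half the minimum of the two numbers $P(z\pm cu)$.

The density $P'$ has mean $(z_0,\beta)$ with $\beta\ge2/5$. Sorting two numbers is an $\ell_1$-contraction, so $P'$ inherits the hypothesis for $i<n$. It vanishes outside the convex set
$$K'=\{(z,b):\ 0\le b\le1,\ \ \exists\, |t|\le c(1-b)\text{ with both }z+(t\pm cb)u\in K\}.$$
Induction guarantees $(z_0+\sum_{i<n}x_iu_i,\beta)\in K'$. Let $t_n$ be the corresponding $t$. This works because $c(1-\beta)\le\frac32$ and $c\beta\ge1$. ∎

**Lemma 5.** Let $\mathcal A$ be a finite family of rows $a\in\mathbb R^n$ with $\sum_{a}a_i^2\le1$ for each $i$. Let $\mathcal L$ be symmetric and convex, with $\gamma(\mathcal L)\ge0.95$. Then a $\frac32$-strategy guarantees $x\in100\mathcal L$ and
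$$|\langle a,x\rangle|\le200\min(1,|a|^{1/2})\qquad(a\in\mathcal A).$$

*Proof.* Discard zero rows and put $s_a=\min(1,|a|^{1/2})$. Let $g$ be standard Gaussian in $\mathbb R^n$. Let $\zeta_a$ be independent with density $\cos^2(\pi z/2)$ on $[-1,1]$, the density used by Smirnov–Vershynin and in [GFL]. Define $Z_a$ by clipping $\langle a,g\rangle$ to $[-s_a,s_a]$ and adding $s_a\zeta_a$.

The density $\rho$ of $(g,Z)$ is even and Lipschitz. Its logarithmic derivative in the direction $u_i=(e_i,(a_i)_a)$ is
$$-g_i-\pi\sum_a\frac{a_i}{s_a}\,\mathbf 1\{|\langle a,g\rangle|>s_a\}\tan(\pi\zeta_a/2).$$
The tangents are independent, with mean 0 and variance 1. By Chebyshev's inequality, $\Pr(|\langle a,g\rangle|>s_a)\le s_a^2$. So the displayed variable has second moment at most $1+\pi^2$, and $\|\partial_{u_i}\rho\|_1<4$.

Translation by $u_i/20$ therefore changes $\rho$ by at most $0.1$ in total variation. After conditioning on $g\in\mathcal L$, the change is at most $0.2$. Apply Lemma 4 to the vectors $u_i/100$ and the set $\mathcal L\times\prod_a[-2s_a,2s_a]$. ∎

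Suppose $\mathcal A$ includes the rows of a matrix $A$, written in a basis of left singular vectors. This change of basis preserves column norms. Lemma 5 then gives
$$|Ax|^2\le C\|A\|_*,\tag{1}$$
where $\|\cdot\|_*$ is the trace norm.

### 2.2 Reduction to an average over time

Rescale so that $|v_i|\le\delta=1/800$. Let $\mathcal B$ be the set of $b\in\mathbb R^n$ for which some 2-strategy $\varepsilon$ guarantees
$$\varepsilon\in300L,\qquad y_t:=\sum_{i\le t}\varepsilon_iv_i\in100K,\qquad |y_t|\le b_t\quad(t\le n).$$
We show that for every strictly positive probability vector $\mu$, some $b\in\mathcal B$ has $\langle\mu,b\rangle\le C\sqrt d$. Since $\mathcal B$ is convex, separation then gives $b\in\mathcal B$ with all entries at most $2C\sqrt d$, proving the theorem.

Append the vectors $\delta e_1,\dots,\delta e_d$ to the sequence. Put
$$\Gamma_k=(I-v_kv_k^T)^{1/2}=I-\beta_kv_kv_k^T,\qquad\tfrac12\le\beta_k\le1.$$
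For $x\in\mathbb R^{n+d}$ define $y_0=0$ and $y_k=\Gamma_ky_{k-1}+x_kv_k$. Then $y_t=\sum_{i\le t}\varepsilon_iv_i$, where
$$\varepsilon_k=x_k-\beta_k(Ux)_k,\qquad (Ux)_k:=\langle v_k,y_{k-1}\rangle.$$
The matrix $U$ is strictly lower triangular. Summing the identity
$$|y_k|^2+\big((Ux)_k-\sqrt{1-|v_k|^2}\,x_k\big)^2=|y_{k-1}|^2+x_k^2$$
gives $\|U\|_{\rm op}\le2$.

Set $w_i(t)=\Gamma_t\cdots\Gamma_{i+1}v_i$ for $i\le t$, and $w_k(t)=\Gamma_{t+1}\cdots\Gamma_{k-1}v_k$ for $k>t$. Then
$$y_t=\sum_{i\le t}x_iw_i(t),\qquad U_{ki}=\langle w_k(t),w_i(t)\rangle\quad(i\le t<k).\tag{2}$$
Telescoping $\Gamma_k^2+v_kv_k^T=I$ gives
$$\sum_{i\le t}w_i(t)w_i(t)^T\preceq I,\qquad\sum_{k>t}w_k(t)w_k(t)^T\preceq I.\tag{3}$$
For $t\le n$, the appended vectors make the second sum at least $\delta^2I$.

By (2) and (3), the columns of $U$ have length at most $\delta$, and each map $x\mapsto y_t$ is a contraction. Anderson's inequality now shows that
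$$\mathcal L=\{x:\ (\varepsilon_i)_{i\le n}\in3L,\ y_t\in K\text{ for all }t\le n\}$$
has Gaussian measure at least $0.98$.

We apply Lemma 5 with this $\mathcal L$, including the rows of $U/(2\delta)$ in $\mathcal A$. This gives $\|Ux\|_\infty\le\frac12$, so $\varepsilon$ is a 2-strategy. The remaining rows are chosen next.

### 2.3 Decomposing $U$ into rectangles

Place index $i$ at the point $s_i$, where $s_1=0$ and $s_{t+1}=s_t+\mu_t$. Place all appended indices at 1. For $z\in(s_t,s_{t+1})$ write $y(z)=y_t$ and $w_i(z)=w_i(t)$.

For $r\ge0$, let $W_r(z)$ be the union of the dyadic interval of length $2^{-r}$ containing $z$ and its two neighbours. The set $W_r\setminus W_{r+1}$ consists of an interval $I_r$ to the left of $z$ and an interval $J_r$ to the right. Their points are at distance between $2^{-r-1}$ and $2^{1-r}$ from $z$.

Let $A_{r,r'}(z)$ be the submatrix of $U$ with columns placed in $I_r$ and rows placed in $J_{r'}$. For fixed $j$, the blocks $A_{r,r+j}(z)$ have disjoint rows. So (2) and the lower bound following (3) give
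$$\delta|y(z)|\le\sum_{j\in\mathbb Z}\Big(\sum_r|A_{r,r+j}(z)x|^2\Big)^{1/2}.\tag{4}$$

For fixed $j$, each entry $U_{ki}$ lies in $O(1)$ distinct blocks as $r$ and $z$ vary. Indeed, $s_k-s_i$ determines $r$ up to an additive constant, and then each of the two intervals has $O(1)$ possibilities.

Only finitely many submatrices occur. Include each in $\mathcal A$ with weight $c2^{-|j|/4}$, using the least $|j|$ for which it occurs. For a small absolute $c$, the column hypothesis of Lemma 5 holds. By (1),
$$|A_{r,r+j}(z)x|^2\le C2^{|j|/4}\|A_{r,r+j}(z)\|_*.\tag{5}$$

We claim that
$$\int_0^1\sum_r\|A_{r,r+j}(z)\|_*\,dz\le C2^{-|j|/2}d.\tag{6}$$
By symmetry take $j\ge0$, and put $h=2^{-r}$. Any $z'\in[z-h/4,z-h/8]$ separates $I_r$ from $J_{r+j}$. Factoring a nonempty block at $z'$ by (2) gives
$$\|A_{r,r+j}(z)\|_*\le2^{-j/2}\sum_{s_i\in I_r}|w_i(z')|^2+2^{j/2}\sum_{s_k\in J_{r+j}}|w_k(z')|^2.$$
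Every term of these two sums occurs in
$$E_r(z')=\sum_{i:\ h/8\le|s_i-z'|\le3h}|w_i(z')|^2.$$
A given $k$ occurs in the second sum only for a set of $z$ of measure at most $2^{1-j}h$. Averaging over $z'$ and integrating over $z$ therefore yields
$$\int_0^1\|A_{r,r+j}(z)\|_*\,dz\le C2^{-j/2}\int_0^1E_r(z')\,dz'.$$
By (3), $\sum_rE_r(z')\le Cd$. This proves (6).

Finally, (4) and (5) give a bound on $|y(z)|$ that does not depend on $\sigma$. By (6) and Cauchy–Schwarz, its integral is at most $C\sum_j2^{-|j|/8}\sqrt d$. Let $b_t$ be the average of this bound over $(s_t,s_{t+1})$. Then $b\in\mathcal B$ and $\langle\mu,b\rangle\le C\sqrt d$. ∎

## 3. Proof of Theorem 1

We cut the family recursively through $O(d)$ levels. At level $j$, some directions are so well represented that errors in them can be corrected, and in others the vectors are negligible. At most $D_j$ dimensions remain, where $\sum_jD_j=O(d)$. Theorem 2 handles these at a cost $O(D_j)$ in a smooth potential.

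Write $\|\cdot\|=\|\cdot\|_p$, so that $\|y\|\le|y|\le\sqrt d\|y\|$. By [GS] we may assume that $d$ exceeds an absolute constant, chosen last. For a family $F$, put $\Sigma F=\sum_{v\in F}v$ and $G_F=\sum_{v\in F}vv^T$.

### 3.1 The potential

Let $q=2p$ if $p<\log d$, and $q=\log d$ otherwise. There are a finite probability space $\Omega$ and a linear map $T:\mathbb R^\Omega\to\mathbb R^d$ such that
$$\text{every }y\text{ equals }Tf\text{ for some }f\text{ with }\|f\|_\infty\le\|y\|,\qquad\|Tf\|\le C\|f\|_{L_q}.\tag{7}$$

For $p\ge\log d$, take the identity and the uniform measure. Otherwise let $Z$ have independent symmetric $p'$-stable coordinates, where primes denote conjugate exponents. For $r=1$ and $r=q'$, the moment $\mathbb E|Z_1|^r$ is comparable to $\Gamma(1-r/p')$, hence to $p$. After rescaling $Z$ and approximating it by a finitely valued vector,
$$\|\theta\|_{p'}\le\|\langle\theta,Z\rangle\|_{L_1}\le\|\langle\theta,Z\rangle\|_{L_{q'}}\le C\|\theta\|_{p'}.$$
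By duality, $Tf=\mathbb E fZ$ satisfies (7).

Set $\lambda=\sqrt{q/d}\le d^{-1/3}$ and
$$\varphi(f)=\lambda^{-2}\log\mathbb E\cosh(\lambda f).$$
This function is convex, coercive, and $\sqrt d$-Lipschitz for $\|\cdot\|_\infty$. Since $|s|^q\le2q^q\cosh s$,
$$\varphi(f)=O(d)\quad\Longrightarrow\quad\|Tf\|=O(\sqrt{qd}).\tag{8}$$

Let $M_f$ be the probability measure with density proportional to $\cosh(\lambda f)$. Recall that $\|h\|_{\psi_2(M)}$ is the least $s$ with $\mathbb E_Me^{h^2/s^2}\le2$. Direct calculation gives
$$\varphi(f+h)-\varphi(f)-\langle\nabla\varphi(f),h\rangle=\lambda^{-2}\log\mathbb Ee^{\lambda(Y-\mathbb EY)},$$
for a variable $Y$ such that $|Y|$ has the law of $|h|$ under $M_f$. Standard moment generating function bounds show that this remainder is at most
$$C\|h\|^2_{\psi_2(M_f)},\qquad\text{and also }O(\|h\|_{L_2(M_f)}^2)\text{ if }\lambda\|h\|_\infty=O(1).\tag{9}$$

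### 3.2 Levels and pieces

Let $G=G_F$ for the whole family $F$. Fix a power of two $B\in[d^{150},2d^{150}]$. Put $\mu_0=1$ and $\mu_{j+1}=\mu_j/B_j$. Let $N_j$ be the span of the eigenvectors of $\mu_jG$ with eigenvalue at least $d^{60}$.

If $N_j\ne0$ and some power of two greater than $B$ would give $N_{j+1}=N_j$, let $B_j$ be the largest such power. Otherwise let $B_j=B$. The dimension drops at least every second step, so $N_{2d}=0$. Also, $\mu_jG\preceq Bd^{60}I$ on $N_{j+1}^\perp$.

Set $N_j=\mathbb R^d$ for $j<0$, and let $\pi_j$ be the orthogonal projection onto $N_j^\perp$. Define
$$n_j=\dim N_j,\qquad D_j=1+n_{j-2}-n_{j+5},\qquad\Phi_j(y)=\min\{\varphi(f):Tf\in y+N_j\}.$$
Each $\Phi_j$ is convex and $\sqrt d$-Lipschitz. At a minimizer $f$ we have $\nabla\varphi(f)=T^T\theta$, where $\theta\perp N_j$ is a subgradient of $\Phi_j$ at $y$.

Put $\eta=d^{-5}$. A *piece of level $j$* is a subfamily $F$, with endpoints $a$ and $b=a+\Sigma F$, satisfying the following conditions.

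- **(P1)** $(1-2\eta)^j\mu_jG-d^{40}I\preceq G_F\preceq(1+2\eta)^j\mu_jG+d^{40}I$.
- **(P2)** $F=F_0\sqcup X$, where $|X|\le C_1\sqrt{D_j}$ and $\sum_{v\in F_0}|\pi_{j-1}v|^2\le\eta^2$.
- **(P3)** For all $k\ge j$, both $\Phi_k(a)$ and $\Phi_k(b)$ are at most $C_2\big(2\sum_{0\le i<j}D_i+n_j-n_k\big)$.

Here $C_1,C_2$ are absolute constants. The whole family, with $a=b=0$, is a piece of level 0.

**Proposition 6.** For $j\le2d$, every piece of level $j$ can be arranged as a succession of pieces of level $j+1$, with $X$ inserted between two of them.

This implies Theorem 1. Iterate the proposition to level $2d+1$. Since $\sum_jD_j=O(d)$, (P3) and (8) bound every endpoint by $O(\sqrt{qd})$. Traversing a set $X$ moves at most $O(\sqrt d)$ from an endpoint.

In a piece of the last level, every vector of $F_0$ has length at most $\eta$. Traverse $X$, then order $F_0$ by applying [GS] to its centered vectors. The path stays within $2d\eta$ of the segment from $a+\Sigma X$ to $b$.

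### 3.3 Doubling

For an ordered partition of vectors $z_i$ into $m$ possibly empty cells, define the *deviations*
$$y_k=\sum_{\text{first }k\text{ cells}}z_i-\frac km\sum_iz_i.$$
We use Chobanyan's transference [Cho]. List the vectors cell by cell and sign them. Let $y'_k$ be the signed sum of the first $k$ cells. Form $2m$ cells by taking the positive parts in order, followed by the negative parts in reverse order. The new deviations are $\frac12(y'_k\pm y_k)$.

Start from one cell and repeat. If all signed partial sums can always be kept in a symmetric convex set, then all deviations stay in that set.

### 3.4 Proof of Proposition 6

Write $D=D_j$ and $\Psi=\Phi_{j+1}$. By (P3) and (8), $\|a\|,\|b\|\le d$. Implicit constants below do not depend on $C_2$.

Call $y$ *tame* if $|\pi_{j+5}y|=O(d^{5/2})$ and $|y|=O(d^{73}B)$.

**Step 1: a Euclidean norm adapted to the endpoints.**

Let $f_a,f_b$ attain $\Psi(a),\Psi(b)$, with subgradients $\theta_a,\theta_b$. Put $M=(M_{f_a}+M_{f_b})/2$ and
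$$\|h\|_\circ=\begin{cases}\|h\|_{L_2(M)}+\|h\|_\infty/\sqrt D&\text{if }D\le d^{1/3},\\ \|h\|_{\psi_2(M)}&\text{otherwise.}\end{cases}$$
Define the seminorm $[y]=\min\{\|h\|_\circ:Th\in y+N_{j+1}\}$. Then $[y]\le2\|y\|$. By (9),
$$[y]=O(\sqrt D)\quad\Longrightarrow\quad\Psi(c+y)\le\Psi(c)+\langle\theta_c,y\rangle+O(D)\qquad(c=a,b).\tag{10}$$

Let $P$ be the orthogonal projection onto $V=N_{j-1}\cap N_{j+5}^\perp$. Note that $\dim V+1\le\min(D_j,D_{j+1})$. For a probability measure $\nu$ on $\Omega$, give $V$ the Euclidean norm
$$|y|_\nu=\min\{\|h\|_{L_2(M+\nu)}:Th\in y+N_{j+5}\}.$$
The minimizer $\Lambda y$ is linear in $y$. By (7) and (P2), $|Pv|_\nu\le2\sqrt2$ for $v\in F_0$.

As in Lewis's change of density, choose $\nu$ to maximize the determinant of this quadratic form. The derivative of its logarithm in $\nu(\omega)$ is $\sum_i(\Lambda e_i)(\omega)^2$, where $(e_i)$ is an orthonormal basis. The $\nu$-average of these derivatives is at most $\dim V$. Optimality therefore gives
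$$\sum_i(\Lambda e_i)(\omega)^2\le D\quad\text{for every }\omega.\tag{11}$$
In particular, $\|\Lambda y\|_\infty\le\sqrt D|y|_\nu$. Also $\|\Lambda y\|_{L_2(M)}\le|y|_\nu$.

If $D\le d^{1/3}$, it follows that $\|\Lambda y\|_\circ\le2|y|_\nu$.

If $D>d^{1/3}$, then for $|y|_\nu=1$ convexity gives
$$\mathbb E_Me^{(\Lambda y)^2/s^2}\le1+(e^{D/s^2}-1)/D.$$
So $y\mapsto\|\Lambda y\|_\circ$ is $\sqrt{D/\log D}$-Lipschitz. Its Gaussian median is $O(\sqrt D)$, by (11) and Markov's inequality. By Gaussian concentration, $\{y:\|\Lambda y\|_\circ\le C\sqrt D\}$ has measure at least $1-d^{-300}$. In this case we use this set, times $\mathbb R$, as the set $K$ in Theorem 2.

**Step 2: dividing $F_0$ into $B_j$ cells.**

Put
$$E=\{v\in F_0:|\pi_jv|>d^{-42}\},\qquad H=E\cup\{v\in F_0:|\pi_{j+1}v|>\eta\}.$$
By (P1), $\sum_F|\pi_jv|^2\le3d^{61}$ and $\sum_F|\pi_{j+1}v|^2\le3d^{61}B$. Hence $|E|\le B$ and $|H|\le d^{72}B$.

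Divide $H$ by repeated doubling. In each round, apply Theorem 2 to the vectors $(Pv,\mathbf 1_E(v))/3\in V\oplus\mathbb R$. By Step 1, the deviations $(y,t)$ of $(Pv,\mathbf 1_E(v))$ satisfy
$$|y|_\nu+|t|=O(\sqrt{\dim V+1}),\qquad\|\Lambda y\|_\circ=O(\sqrt D).\tag{12}$$

Take $L$ to be an intersection of polynomially many slabs. This lets us require $|\langle u,\varepsilon\rangle|\le\ell|u|$ for each of their normals $u$, with $\ell=O(\sqrt{\log d})$. We use this in two ways.

- Every signed partial sum of $\pi_{j-1}v$ has length at most $\ell\eta\le1$. The same then holds for the deviations of $\pi_{j-1}v$.
- In each current cell $Y$, the signed sums of $1$ and of each entry of $vv^T$ are at most $\ell\sqrt{|Y|}$ in absolute value.

Let $m_r$ be the largest cell size after $r$ rounds. Let $\Delta_r$ be the largest absolute entry of any $G_Y-2^{-r}G_H$. Then
$$m_{r+1}\le\tfrac12(m_r+\ell\sqrt{m_r}),\qquad \Delta_{r+1}\le\tfrac12(\Delta_r+\ell\sqrt{m_r}).$$
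These give $\sqrt{m_r}\le\sqrt{2^{-r}|H|}+2\ell$. At the end, $m_r\le2d^{72}$ and $\Delta_r=O(\ell d^{36})$.

Divide $F_0\setminus H$ by doubling too, applying [BG] to
$$\big(v/\sqrt d,\ \ vv^T/d,\ \ \pi_{j+1}v/\eta,\ \ d^{84}|\pi_jv|^2\big).$$
Each component has length at most 1, and the total dimension is at most $2d^2$. So each component has deviations of length at most $4d^2$.

Merge the two partitions cell by cell. The resulting cells $Y$ have these properties.

- **(C1)** $\|G_Y-G_F/B_j\|_{\rm op}\le d^{38}$.
- **(C2)** $|Y\cap E|\le C_1\sqrt{D_{j+1}}$, and $\sum_{Y\setminus E}|\pi_jv|^2\le3d^{-12}$.
- **(C3)** Every deviation $y$ of the vectors $v$ is tame and has $[y]=O(\sqrt D)$.

The first part of (C2) follows from (12) and $|E|\le B_j$; this fixes $C_1$. In the second part, $H$ contributes at most $2d^{72}d^{-84}$, and the rest at most $3d^{61}/B+8d^{-82}$.

For (C3), the component in $V$ coming from $H$ is controlled by (12), and has length $O(d^{3/2})$ by (7) and (11). All other contributions are tame and have length $O(1)$ modulo $N_{j+1}$.

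**Step 3: ordering the cells.**

We now remove the linear term in (10). Put $w=\Sigma X$, so that $[w]=O(\sqrt D)$. Form one group from $X$ and the first half of the cells, and another from the second half. Their sums are $\frac12(b-a)\pm e$, with $[e]=O(\sqrt D)$. Choose the sign of $e$ so that $\langle\theta_a+\theta_b,e\rangle\le0$, and put first the group with sum $\frac12(b-a)+e$.

Consider the deviations of the cells within the first group. Rotate these cells cyclically to start where $\langle\theta_a,\cdot\rangle$ is largest. All new deviations then have $\langle\theta_a,\cdot\rangle\le0$. If $X$ belongs to this group, insert it after the first cell when $\langle\theta_a,w\rangle\le0$, and after the last cell otherwise.

Every position at an end of one of these cells now has the form
$$z=(1-\tau)a+\tau\big(\tfrac{a+b}2+e\big)+y,\qquad[y]=O(\sqrt D),\quad\langle\theta_a,y\rangle\le1.$$
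Here $\tau$ is the fraction of the group's cells already used. The set $X$ contributes $-\tau w$ or $(1-\tau)w$ to $y$. That contribution pairs positively with $\theta_a$ only when $\tau=2/B_j$, and the pairing is then at most 1.

Write $z$ as the convex combination
$$z=(1-\tau)(a+y)+\tfrac\tau4\big((a+2e)+(b+2e)+(a+4y)+b\big).$$
Convexity and (10) give
$$\Psi(z)\le\max(\Psi(a),\Psi(b))+O(D).\tag{13}$$
Arrange the second group in the same way, working backwards from $b$. Then (13) holds at both ends of every cell, and all these positions are tame.

**Step 4: correcting the cuts.**

It remains to control $\Phi_k$ for $k>j+1$. Consider two consecutive cells. Let $z$ be the position at the end of the left cell, and let $R$ be the right cell with $E$ removed. We will move a subset $S\subseteq R$ into the left cell.

Let $f$ attain $\Psi(z)$, with subgradient $\theta$. By (P3), (13) and (8), $\|Tf\|\le d$. So the vector
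$$c=Tf-z-\eta(I-\pi_{j+1})\Sigma R$$
is tame and lies in $N_{j+1}$. Put $\Theta=G_R+d^{40}I$. By (P1), (C1) and (C2), $\Theta\succeq\frac12\mu_{j+1}G+I$. The eigenvalues of $\mu_{j+1}G$ are at least $d^{60}$ on $N_{j+1}$, and at least $B^4d^{60}$ on $N_{j+5}$. Hence
$$c^T\Theta^{-1}c\le4d^{-54}.$$

The weights $x_v=\eta+\langle v,\Theta^{-1}c\rangle$, for $v\in R$, therefore lie in $[0,2\eta]$. They satisfy
$$z+\sum_Rx_vv=Tf+\eta\pi_{j+1}\Sigma R-d^{40}\Theta^{-1}c=Tf+O(d^{-2}).\tag{14}$$

We round $x$ to $\mathbf 1_S$. First move to a vertex of the polytope in $[0,1]^R$ on which $\sum x_vv$ and $\sum x_vvv^T$ are unchanged. At most $2d^2$ coordinates remain fractional. However these are rounded,
$$G_S\preceq2\eta G_R+2d^3I.\tag{15}$$
For the remaining rounding, replace $v$ by $\tilde v=v-\pi_jv\in N_j$. By (C2), this causes total error $O(d^{-4})$. Write $\tilde v=Th_v$ with $\|h_v\|_\infty\le2$.

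List linear functionals on $N_j$, starting with $\theta$, so that for each $k\ge j+1$ the first $n_j-n_k+1$ have common kernel $N_k$. While $s\ge2$ coordinates are fractional, we make a change $\xi$ to them with three properties:

1. The first $\lfloor s/2\rfloor$ functionals (all of them, if there are fewer) vanish on $\sum\xi_v\tilde v$.
2. At least $s/4$ coordinates become integral.
3. $\|\sum\xi_vh_v\|_{\psi_2(M_f)}=O(\sqrt s)$.

Such a change comes from the Lovett–Meka walk [LM]. Run Brownian motion for time 8 in the subspace given by property 1, freezing coordinates when they reach 0 or 1. If $s'$ coordinates freeze, then $s\ge\mathbb E|\xi|^2\ge8(s/2-\mathbb Es')$. So property 2 holds with probability at least $1/6$. Each coordinate of $\sum\xi_vh_v$ is a continuous martingale with quadratic variation at most $32s$. By Markov's inequality, property 3 holds with probability at least $0.9$.

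If one fractional coordinate remains, round it in a direction that does not increase $\langle\theta,\sum x_v\tilde v\rangle$.

Fix $k\ge j+1$. The rounds with $s\ge2(n_j-n_k+1)$ change the sum only within $N_k$. In the later rounds, the bounds in property 3 form a geometric series. So by (14), the new position $z'=z+\Sigma S$ satisfies
$$z'\in T(f+h)+N_k+O(d^{-2})$$
for some $h$ with $\langle\theta,Th\rangle\le0$ and $\|h\|_{\psi_2(M_f)}^2=O(n_j-n_k+1)$. By (9),
$$\Phi_k(z')\le\Psi(z)+O(D+n_{j+1}-n_k).\tag{16}$$

If $X$ sits at this cut, the right cell now starts at $z'+w$. Add to $h$ a preimage of $w$ with sup norm $O(\sqrt D)$. Since $\Psi(z)+\langle\theta,w\rangle\le\Psi(z+w)$, (16) also holds with $z'+w$ and $z+w$ in place of $z'$ and $z$.

**Step 5: the corrected cells are pieces of level $j+1$.**

Make the correction at every internal cut. Each cell loses at most one set $S$ and gains at most one. Each cut moves only by its own $\Sigma S$.

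- (P1) follows from (P1) at level $j$, (C1) and (15).
- (P2) follows from (C2), with $Y\cap E$ as the new set $X$. No element of $E$ moved, and the other vectors come from at most two cells.
- For (P3), the old endpoints $a,b$ satisfy the new bound. By (13) and (16), every new endpoint satisfies
$$\Phi_k\le C_2\Big(2\sum_{i<j}D_i+D\Big)+C(D+n_{j+1}-n_k).$$
This is (P3) at level $j+1$ once $C_2\ge C$.

Proposition 6 and Theorem 1 follow. ∎

## 4. Proof of Theorem 3

Let $u_A$ be the uniform probability vector on $A\subseteq\{1,\dots,d\}$. Put $\rho_m=\frac12\sum_{k=2}^m(k(k-1))^{-1/2}$, so that $\rho_d>\frac12\log d$. The theorem is the case $|A|=d$, $W=0$, $y_0=0$ of the following claim.

**Claim.** Let $|A|=m$ and $\rho<\rho_m$. Let $W$ be a subspace of vectors that are constant on $A$, with $u_A\notin W$. There is a finite sequence in the unit ball of $W^\perp$ such that every signed walk along it, from any start $y_0$, reaches a coordinate value at least $\langle u_A,y_0\rangle+\rho$.

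*Proof.* For $m=1$, use the empty sequence. Otherwise let $A=\{1,\dots,m\}$ and $g_i=u_{A\setminus i}-u_A$. These vectors sum to zero, are orthogonal to $W'=W+\mathbb Ru_A$, and have length $\delta=(m(m-1))^{-1/2}$.

Choose $\rho'<\rho_{m-1}$ with $\rho'+\delta/2>\rho$. By induction there is a sequence $\mathcal S_i$ for $(A\setminus i,W',\rho')$.

For small $\kappa>0$, put $M_i=u_A-\kappa(g_1+\dots+g_i)$. These are probability vectors on $A$, and $M_0=M_m=u_A$. *Stage $i$* has three parts:

1. The reverse of $\mathcal S_i$, projected onto $(W+\mathbb RM_{i-1})^\perp$.
2. The vector $g_i/\delta$, projected onto $(W+\mathbb R(M_{i-1}+M_i))^\perp$.
3. The sequence $\mathcal S_i$, projected onto $(W+\mathbb RM_i)^\perp$.

Since $u_A\notin W$, the projections change these vectors by $o(1)$ as $\kappa\to0$. Our sequence cycles through stages $1,\dots,m$ many times.

Put $h_0=\langle u_A,y_0\rangle$, and suppose a signed walk keeps every coordinate below $h_0+\rho$. Let $y^-,y^+$ be the positions before and after the middle vector of a stage $i$, and let $\bar y$ be their midpoint. Apply the property of $\mathcal S_i$ backwards from $y^-$ and forwards from $y^+$. This gives
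$$\langle u_A+g_i,\bar y\rangle+\rho'+\delta/2\le h_0+\rho+o(1).\tag{17}$$

Call $\langle M_{i-1},y\rangle$ the *height* before the middle vector, and $\langle M_i,y\rangle$ the height after it. By the orthogonality conditions, the stage changes the height by exactly $-\kappa\langle g_i,\bar y\rangle$.

Suppose the stage starts at height at least $h_0$. The height is a weighted average of the coordinates in $A$, all of which are below $h_0+\rho$. So those coordinates are within $O_m(1)$ of $h_0$, and $\langle u_A,\bar y\rangle\ge h_0-o(1)$. By (17), the height increases by at least
$$\kappa\big(\rho'+\delta/2-\rho-o(1)\big).$$
All error terms are uniform in the start and the signs, so for small $\kappa$ this is a fixed positive amount. After enough stages the height exceeds $h_0+\rho$, a contradiction. ∎
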